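\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ph}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{The Stability of Heat Kernels and Green Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ and $\nu$ be symmetric probability measures with finite generating supports on an infinite group, with $\nu(e)>0$. We prove that $\nu^{(n)}(x)\geq\mu^{(n)}(x)^C$ whenever the left side is nonzero, and that in the transient case the two Green metrics are bi-Lipschitz equivalent. On the logarithmic scale, this extends the stability theorem of Pittet and Saloff-Coste from return probabilities to all transition probabilities. Both results extend to quasi-isometries of graphs of bounded degree.
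\end{abstract}

\section{Introduction}

A basic problem about random walks is to decide which of their features belong to the underlying space and which depend on the choice of steps. Let $\Gamma$ be an infinite finitely generated group. By a \emph{step distribution} we mean a symmetric probability measure $\mu$ whose support is finite and generates $\Gamma$. Its convolution power $\mu^{(n)}(x)$ is the probability that the corresponding walk moves from the identity $e$ to $x$ in $n$ steps; see \cite{Wo00} for background. For $x=e$ the stability problem is well understood. Kesten \cite{Ke59} showed that return probabilities decay exponentially if and only if $\Gamma$ is non-amenable. Pittet and Saloff-Coste \cite{PS00} showed that any two step distributions satisfy $\mu^{(2Cn)}(e)\leq C\nu^{(2n)}(e)$ for some integer $C$.

This paper concerns the same problem for general $x$. Earlier results require further information about the space. Hebisch and Saloff-Coste \cite{HS93} proved two-sided Gaussian bounds on groups of polynomial growth, and there is a stability theory for graphs satisfying Harnack inequalities \cite{De99,BaBa04,BM18}. On the lamplighter group, Revelle \cite{Re03} and Brofferio and Woess \cite{BW05} obtained precise off-diagonal estimates for particular step distributions. There are also reasons to doubt that a general theorem exists. Comparing two quadratic forms does not compare their off-diagonal entries, and Lyons \cite{Ly87} showed that even the Liouville property of a weighted graph can be destroyed by a bounded change of weights.

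A test case is the \emph{Green metric} of Blach\`ere and Brofferio \cite{BlBr07}, defined for a transient walk by
\[
d_\mu(x,y)=-\log\Pr[\text{the walk started at $x$ ever visits $y$}].
\]
The speed of the walk in this metric is its asymptotic entropy \cite{BHM08}. The Green metric is comparable to the word metric on non-amenable groups, and to its logarithm on groups of polynomial growth. As far as we know, it has remained open whether $d_\mu$ and $d_\nu$ must be comparable on an arbitrary group.

We answer this question affirmatively, and we settle the stability problem for all transition probabilities on the logarithmic scale.

\begin{theorem}\label{mainthm}
Let $\mu$ and $\nu$ be step distributions on an infinite group $\Gamma$. There is a constant $C$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\nu(e)>0$, then $\nu^{(n)}(x)\geq\mu^{(n)}(x)^C$ for all $n\geq1$ and all $x\in\supp\nu^{(n)}$.
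\item If the walks are transient, then $C^{-1}d_\mu\leq d_\nu\leq Cd_\mu$.
\end{enumerate}
\end{theorem}

\noindent The power in (i) cannot be replaced by a constant factor and a linear change of time, even on a free group. Our argument does not use the group structure. At its core is a sharp inequality which holds on every graph.

\begin{theorem}\label{sharpthm}
Let $p_t$ and $p'_t$ be the transition probabilities of two continuous-time walks on a connected, locally finite graph, with symmetric jump rates $c$ and $c'$. If $K^{-1}c\leq c'\leq Kc$, then for all $t>0$ and all vertices $x,y$,
\[
p_t(x,y)^K\leq p'_t(x,y)\leq p_t(x,y)^{1/K}.
\]
\end{theorem}

In Section~\ref{s:var} we write the logarithm of the heat kernel, and a variant of the Green metric, as the values of minimization problems, and we deduce Theorem~\ref{sharpthm}. Section~\ref{s:coarse} contains three lemmas that allow us to change the graph as well as the rates. In Section~\ref{s:main} we show that both quantities are quasi-isometry invariants (Theorem~\ref{qithm}), derive Theorem~\ref{mainthm}, and give an application to lamplighter groups. Section~\ref{s:conclusion} treats sharpness and some remaining questions.

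\paragraph*{Notation.}
A \emph{network} $(V,c,m)$ is a connected, locally finite graph on $V$ with conductances $c(u,v)=c(v,u)>0$ on its edges and masses $m(u)>0$ on its vertices. We put $c=0$ on non-edges, and a sum over edges $uv$ counts each edge once. The associated walk $X_t$ jumps from $u$ to $v$ at rate $c(u,v)/m(u)$, and is killed if it explodes. Its semigroup $P_t$ is self-adjoint on $\ell^2(m)$. Using the orthonormal basis $e_x=\one_x/\sqrt{m(x)}$, we define the \emph{heat kernel}
\[
p_t(x,y)=\ip{e_x}{P_te_y}=\sqrt{m(x)/m(y)}\;{\Pr}_x[X_t=y]\in(0,1].
\]
In a transient network, the Green function $g(x,y)=m(y)^{-1}\int_0^\infty\Pr_x[X_t=y]\,dt$ is symmetric and independent of $m$. We define $d\geq 0$ and $\theta\geq0$ by
\[
e^{d(x,y)}=\cosh\theta(x,y)=\frac{\sqrt{g(x,x)g(y,y)}}{g(x,y)},
\qquad\text{so that}\qquad d\leq\theta\leq d+\log2.
\]
Equivalently, $e^{-2d(x,y)}=\Pr_x[\text{visit }y]\Pr_y[\text{visit }x]$. Thus $d$ satisfies the triangle inequality, and on a group it is the Green metric.

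The letter $U$ always denotes a finite connected set of vertices, and functions on $U$ are extended by zero. We write
\[
\Delta h(u)=\sum_vc(u,v)(h(v)-h(u)),\qquad \EE(\ph)=\sum_{uv}c(u,v)(\ph(u)-\ph(v))^2.
\]
For the walk killed on leaving $U$ we use the symbols $P^U_t$, $g_U$ and $\theta_U$. On $U$ we have $m\,\partial_tP_t^Uh=\Delta P_t^Uh$ and $-\Delta g_U(\cdot,y)=\one_y$. As $U$ increases to $V$, the entries of $P_t^U$ and $g_U$ increase to those of $P_t$ and $g$. Primes indicate a second network.

\section{Writing the Heat Kernel as a Minimum}\label{s:var}

The main results of this section are Lemmas~\ref{lem:heat} and~\ref{lem:green}. We describe the idea behind them in Section~\ref{ss:idea} and prove them in Section~\ref{ss:formulas}.

\subsection{Separating Mass from Current}\label{ss:idea}

Recall why effective resistance is stable. By Thomson's principle it is the minimum of $\sum j^2/c$ over all unit flows $j$, and the set of unit flows does not depend on $c$. The optimal flow for one network is therefore a competitor for the other. We seek a description of $-\log p_t(x,y)$ of the same kind.

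Consider the walk from $x$ conditioned to be at $y$ at time $t$. At each intermediate time it has a density $\ph^2$ and a net current $j$. These are related by conservation of mass, which again does not involve $c$. For a diffusion, the natural cost of such a pair is
\[
\int\left(c\,|\nabla\ph|^2+\frac{|j|^2}{4c\,\ph^2}\right).
\]
The first term increases with $c$ and the second decreases, so there is no monotonicity. However, both terms are nonnegative, and each changes by a factor of at most $K$ when $c$ does. On a graph, $j^2/4a$ has to be replaced by
\[
\Psi(a,j)=\sup_{\tau\in\mathbb R}\big(j\tau-2a(\cosh\tau-1)\big),\qquad a>0.
\]

\begin{definition}
A \emph{flow} on $U$ is an antisymmetric function $j$ on the oriented edges with both ends in $U$. Its \emph{divergence} is $\dv j(u)=\sum_vj(u,v)$. If $\ph$ is a positive function on $U$, the \emph{cost} of $(\ph,j)$ is
\[
\LL(\ph,j)=\EE(\ph)+\sum_{uv\subseteq U}\Psi\big(c(u,v)\ph(u)\ph(v),\,j(u,v)\big).
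\]
\end{definition}

This functional is not new. It is the joint large deviation rate for the occupation measure and current of a reversible chain; see Maes and Neto\v cn\'y \cite{MN08} and Bertini, Faggionato, and Gabrielli \cite{BFG15}, who build on Donsker and Varadhan \cite{DV75}. Lemma~\ref{lem:heat} below is a graph version of the fluid-dynamic formulation of Schr\"odinger's bridge problem \cite{Le14,CGP16}. Our contribution is to use such formulas to compare different networks. We give direct proofs of everything needed.

The function $\Psi$ is nonnegative, non-increasing in $a$, even in $j$, and non-decreasing in $|j|$. The supremum defining it is attained when $j=2a\sinh\tau$. We also need the following estimates.

\begin{lemma}\label{lem:psi}
Let $a,\alpha,\beta>0$ and $\lambda\geq1$.
\begin{enumerate}[label=(\roman*)]
\item $\Psi(a/\lambda,j)\leq\lambda\Psi(a,j)$ and $\Psi(a,\lambda j)\leq\lambda^2\Psi(a,j)$.
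\item $\Psi(\min(\alpha,\beta)^2,j)\leq2\Psi(\alpha\beta,j)+(\alpha-\beta)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Comparing power series gives $\cosh\lambda\tau-1\geq\lambda^2(\cosh\tau-1)$. Hence
\[
\Psi(a/\lambda,j)=\sup_\tau\Big(j\lambda\tau-\frac{2a}\lambda(\cosh\lambda\tau-1)\Big)\leq\lambda\Psi(a,j).
\]
Since $\Psi(a,\lambda j)=\lambda\Psi(a/\lambda,j)$, this proves (i).

For (ii), assume $j\geq0$. Put $a=\alpha\beta$ and $\sigma=|\log(\alpha/\beta)|$, so that $\min(\alpha,\beta)^2=ae^{-\sigma}$. We claim that for every $\tau$,
\[
j\tau-2ae^{-\sigma}(\cosh\tau-1)\leq j\sigma+\Psi(a,j).
\]
This is clear if $\tau\leq\sigma$. If $\tau=\sigma+\xi$ with $\xi>0$, it follows from
\[
2e^{-\sigma}(\cosh\tau-1)=e^\xi(1-e^{-\tau})^2\geq e^\xi(1-e^{-\xi})^2=2(\cosh\xi-1).
\]
Finally, $j\sigma\leq\Psi(a,j)+2a(\cosh\sigma-1)=\Psi(a,j)+(\alpha-\beta)^2$.
\end{proof}

\subsection{Two Variational Formulas}\label{ss:formulas}

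For positive functions $f,h$ on $U$, define the flow
\[
j_{f,h}(u,v)=c(u,v)\big(f(u)h(v)-f(v)h(u)\big).
\]
Its divergence is $f\Delta h-h\Delta f$. Both formulas come from the next inequality, which is a form of the classical ground state representation.

\begin{lemma}\label{lem:key}
Let $\ph,h$ be positive functions on $U$, let $j$ be a flow on $U$, and put $b=\log(h/\ph)$. Then
\[
-\sum_{u\in U}b(u)\dv j(u)-\sum_{u\in U}\ph(u)^2\,\frac{\Delta h(u)}{h(u)}\leq\LL(\ph,j).
\]
Equality holds if $\ph^2=fh$ and $j=j_{f,h}$ for some positive function $f$.
\end{lemma}

\begin{proof}
We compare the two sides edge by edge. An edge $uv$ with $u\in U$ and $v\notin U$ contributes $c(u,v)\ph(u)^2$ to each. For an edge inside $U$, put $\tau=b(v)-b(u)$ and $a=c(u,v)\ph(u)\ph(v)$. Since $h(v)/h(u)=e^\tau\ph(v)/\ph(u)$, its contribution to the left side is
\begin{multline*}
j(u,v)\tau+c(u,v)\big(\ph(u)^2+\ph(v)^2\big)-2a\cosh\tau\\
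=c(u,v)\big(\ph(u)-\ph(v)\big)^2+\big[j(u,v)\tau-2a(\cosh\tau-1)\big].
\end{multline*}
The bracket is at most $\Psi(a,j(u,v))$, with equality if $j(u,v)=2a\sinh\tau$. If $\ph^2=fh$, then $ae^\tau=c(u,v)f(u)h(v)$ and $ae^{-\tau}=c(u,v)f(v)h(u)$, so $2a\sinh\tau=j_{f,h}(u,v)$.
\end{proof}

A \emph{trajectory} on $U$ is a smooth family $(\ph_s,j_s)_{0\leq s\leq t}$, where each $\ph_s$ is a positive unit vector of $\ell^2(U,m)$, each $j_s$ is a flow on $U$, and
\[
m\,\partial_s(\ph_s^2)=-\dv j_s.
\]
For positive unit vectors $\ph,f$, we write $D(\ph,f)=\sum_Um\ph^2\log(\ph/f)$. This is half the relative entropy of $m\ph^2$ with respect to $mf^2$, so it is nonnegative.

\begin{lemma}\label{lem:heat}
For positive unit vectors $f,h\in\ell^2(U,m)$ and $t>0$,
\[
-\log\ip f{P_t^Uh}=\min\left(D(\ph_0,f)+\int_0^t\LL(\ph_s,j_s)\,ds+D(\ph_t,h)\right),
\]
where the minimum is over all trajectories on $U$.
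\end{lemma}

\begin{proof}
Put $Z=\ip f{P_t^Uh}$ and $h_s=P^U_{t-s}h$. Then $h_s$ is positive and $m\,\partial_sh_s=-\Delta h_s$. Given a trajectory, let $b_s=\log(h_s/\ph_s)$ and $\Phi(s)=\sum_Um\ph_s^2b_s$. Since $\sum_Um\ph_s^2\,\partial_s\log\ph_s=\frac12\partial_s\|\ph_s\|^2=0$, Lemma~\ref{lem:key} gives
\begin{equation}\label{eq:derivative}
\frac{d\Phi}{ds}=-\sum_Ub_s\dv j_s-\sum_U\ph_s^2\,\frac{\Delta h_s}{h_s}\leq\LL(\ph_s,j_s).
\end{equation}
At one end we have $\Phi(t)=-D(\ph_t,h)$. At the other, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\Phi(0)=D(\ph_0,f)+\sum_Um\ph_0^2\log\frac{fh_0}{\ph_0^2}\leq D(\ph_0,f)+\log Z.
\end{equation}
Integrating \eqref{eq:derivative} now shows that $-\log Z$ is at most the value of the trajectory.

To attain equality, let $f_s=Z^{-1}P_s^Uf$, and take $\ph_s^2=f_sh_s$ and $j_s=j_{f_s,h_s}$. Then $\|\ph_s\|=1$ by self-adjointness, and
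\[
m\,\partial_s(\ph_s^2)=h_s\Delta f_s-f_s\Delta h_s=-\dv j_s.
\]
So this is a trajectory. Equality holds in \eqref{eq:derivative} by Lemma~\ref{lem:key}, and in \eqref{eq:jensen} because $fh_0/\ph_0^2$ is the constant $Z$.
\end{proof}

The second formula is a stationary version of the first. It explains why we introduced $\theta$.

\begin{lemma}\label{lem:green}
Let $U\neq V$ and let $x,y\in U$ be distinct. Then
\[
\theta_U(x,y)=\min\big\{\LL(\ph,j):\ph>0\text{ on }U,\ \dv j=\one_x-\one_y\big\}.
\]
Some minimizer satisfies $\ph(z)^2\geq\big(2\sum_vc(z,v)\big)^{-1}$ for both $z\in\{x,y\}$.
\end{lemma}

\begin{proof}
Write $\theta=\theta_U(x,y)$. The restriction of $g_U$ to $\{x,y\}$ is a positive definite matrix with positive entries. Thus $\theta>0$, and the inverse matrix has the form
\[
\begin{pmatrix}\alpha_x&-\beta\\-\beta&\alpha_y\end{pmatrix},
\qquad\text{where }\alpha_x,\alpha_y,\beta>0\text{ and }\sqrt{\alpha_x\alpha_y}=\beta\cosh\theta.
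\]
Any values $h(x),h(y)$ have a unique extension to $U$ with $\Delta h=0$ on $U\setminus\{x,y\}$. By the maximum principle, this \emph{harmonic extension} is nonnegative if both values are, and positive if both values are. It equals $-\Delta h(x)g_U(\cdot,x)-\Delta h(y)g_U(\cdot,y)$, so
\[
-\Delta h(x)=\alpha_xh(x)-\beta h(y),\qquad-\Delta h(y)=\alpha_yh(y)-\beta h(x).
\]
Taking $h(x)=1$ and $h(y)=0$ shows that $\alpha_x\leq\sum_vc(x,v)$, and likewise for $y$.

Let $(\ph,j)$ be any competitor, and let $h$ be the harmonic extension of $h(x)=e^{-\theta/2}\ph(x)$ and $h(y)=e^{\theta/2}\ph(y)$. The left side in Lemma~\ref{lem:key} equals
\begin{equation}\label{eq:square}
\theta+\alpha_x\ph(x)^2+\alpha_y\ph(y)^2-2\beta\ph(x)\ph(y)\cosh\theta
=\theta+\big(\sqrt{\alpha_x}\,\ph(x)-\sqrt{\alpha_y}\,\ph(y)\big)^2.
\end{equation}
Hence $\LL(\ph,j)\geq\theta$.

Conversely, put $r=\sqrt{(\coth\theta)/2}$, and let $f,h$ be the harmonic extensions of
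\[
f(x)=\frac{re^{\theta/2}}{\sqrt{\alpha_x}},\quad
f(y)=\frac{re^{-\theta/2}}{\sqrt{\alpha_y}},\qquad
h(x)=\frac{re^{-\theta/2}}{\sqrt{\alpha_x}},\quad
h(y)=\frac{re^{\theta/2}}{\sqrt{\alpha_y}}.
\]
Take $\ph^2=fh$ and $j=j_{f,h}$. The divergence of $j$ vanishes off $\{x,y\}$ and has sum zero, while
\[
\dv j(x)=\beta\big(f(x)h(y)-h(x)f(y)\big)=2r^2\tanh\theta=1.
\]
So $(\ph,j)$ is a competitor. Equality holds in Lemma~\ref{lem:key} and the square in \eqref{eq:square} vanishes, whence $\LL(\ph,j)=\theta$. Lastly, $\ph(z)^2=r^2/\alpha_z\geq1/(2\alpha_z)$ for $z\in\{x,y\}$.
\end{proof}

We can now compare two networks on the same graph. Theorem~\ref{sharpthm} follows from the next statement by taking $m=1$, $f=e_x$ and $h=e_y$, and then exchanging $c$ and $c'$.

\begin{theorem}\label{formthm}
Let $(V,c,m)$ and $(V,c',m)$ be networks with $K^{-1}c\leq c'\leq Kc$. Then
\[
\ip f{P_t'h}\geq\ip f{P_th}^K
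\]
for all $t>0$ and all nonnegative unit vectors $f,h\in\ell^2(m)$. If the networks are transient, then also $\theta'\leq K\theta$.
\end{theorem}

\begin{proof}
We have $\EE'\leq K\EE$, so Lemma~\ref{lem:psi}(i) gives $\LL'\leq K\LL$. The two networks have the same trajectories. Since $K\geq1$ and $D\geq0$, Lemma~\ref{lem:heat} gives the first inequality for the walks killed outside $U$ and for positive unit vectors on $U$. By continuity it holds for nonnegative unit vectors on $U$. For general $f$ and $h$, apply it to their normalized restrictions to $U$ and let $U$ increase to $V$. In the same way, Lemma~\ref{lem:green} gives $\theta_U'\leq K\theta_U$, and we pass to the limit.
\end{proof}

Multiplying $c$ by a constant rescales time. Hence in every network
\begin{equation}\label{eq:time}
p_s(x,y)\geq p_t(x,y)^{\max(s/t,\,t/s)}\qquad\text{for all }s,t>0.
\end{equation}

\section{Coarse-Geometric Preliminaries}\label{s:coarse}

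Theorem~\ref{formthm} requires the two networks to have the same edges and the same masses. The three lemmas of this section remove these restrictions. Call a network \emph{bounded} if it is infinite, its degrees are bounded, and its masses and edge conductances are bounded away from $0$ and $\infty$. It is convenient to write
\[
\ell_t(x,y)=1-\log p_t(x,y).
\]
Our first lemma moves the endpoints a bounded distance.

\begin{lemma}\label{lem:move}
For each bounded network and each $R$ there is a constant $C$ with the following property. If $\dist(x,x')\leq R$ and $\dist(y,y')\leq R$, then $\ell_t(x',y')\leq C\ell_t(x,y)$ for all $t\geq1$. In the transient case, also $d(x',y')\leq d(x,y)+C$.
\end{lemma}

\begin{proof}
There is $\eta>0$ such that $p_1(u,v)\geq\eta$ whenever $\dist(u,v)\leq R$. By \eqref{eq:time} and the semigroup property,
\[
p_t(x',y')\geq p_{t+2}(x',y')^3\geq\big(\eta^2p_t(x,y)\big)^3.
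\]
The second assertion follows from the triangle inequality, since $d$ is bounded on edges.
\end{proof}

The second lemma changes the masses.

\begin{lemma}\label{lem:mass}
Let $(V,c,m)$ and $(V,c,m')$ be bounded networks with $K^{-1}m\leq m'\leq Km$. Then $\ell'_t(x,y)\leq C\ell_t(x,y)$ for all $t>0$ and all $x,y$, where $C$ depends only on $K$.
\end{lemma}

\begin{proof}
Couple the walks by $X'_{T(s)}=X_s$, where $T(s)=\int_0^s(m'/m)(X_r)\,dr$. The map $T$ sends $[t,2t]$ into $I=[t/K,2Kt]$. Comparing the time spent at $y$ gives
\[
\int_I{\Pr}_x[X'_s=y]\,ds\geq\frac{m'(y)}{m(y)}\int_t^{2t}{\Pr}_x[X_s=y]\,ds.
\]
In terms of heat kernels, this reads
\[
\int_Ip'_s(x,y)\,ds\geq\sqrt{\frac{m'(x)m'(y)}{m(x)m(y)}}\int_t^{2t}p_s(x,y)\,ds.
\]
By \eqref{eq:time}, the left side is at most $2Kt\,p'_t(x,y)^{1/(2K)}$ and the right side is at least $K^{-1}t\,p_t(x,y)^2$. Therefore $p_t'(x,y)\geq\big(p_t(x,y)^2/(2K^2)\big)^{2K}$.
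\end{proof}

The third lemma carries competitors from one graph to another. Let $G$ and $H$ be infinite connected graphs of bounded degree, with unit conductances. Let $\psi\colon V(G)\to V(H)$ be a \emph{quasi-isometry}. This means that for some integer $L\geq1$, every vertex of $H$ is within distance $L$ of the image of $\psi$, and
\[
L^{-1}\dist(u,v)-L\leq\dist(\psi u,\psi v)\leq L\dist(u,v)+L.
\]

Let $S_u$ be the ball of radius $2L$ around $\psi u$, and let $T_z=\{u:z\in S_u\}$. These sets are nonempty and have size at most some constant $M$. Define
\[
w(u,z)=\frac{\one[z\in S_u]}{|T_z|},\qquad m(u)=\sum_zw(u,z),\qquad q_u=\frac{w(u,\cdot)}{m(u)}.
\]
Then $M^{-1}\leq m\leq M$, and $q_u$ is a probability distribution on $S_u$. Give $G$ the masses $m$ and give $H$ unit masses. For $\ph\geq0$ on $U\subseteq V(G)$, put
\[
\hat\ph(z)=\Big(\sum_uw(u,z)\ph(u)^2\Big)^{1/2},\qquad\hat U=\bigcup_{u\in U}S_u.
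\]
If $uv$ is an edge then $\psi v\in S_u$, so $S_u\cup S_v$ is connected. Hence $\hat U$ is finite and connected. If $\ph$ is positive on $U$, then $\hat\ph$ is positive on $\hat U$ and vanishes elsewhere.

\begin{lemma}\label{lem:transfer}
There is a constant $C\geq1$, independent of $U$, and a linear map $j\mapsto\hat\jmath$ from flows on $U$ to flows on $\hat U$, such that the following hold for all positive $\ph,f$ on $U$.
\begin{enumerate}[label=(\roman*)]
\item If $\ph,f$ are unit vectors, then so are $\hat\ph,\hat f$, and $D(\hat\ph,\hat f)\leq D(\ph,f)$.
\item $\dv\hat\jmath=\sum_u\dv j(u)\,q_u$.
\item $\LL_H(\hat\ph,\hat\jmath)\leq C\LL_G(\ph,j)$.
\end{enumerate}
In particular, if $(\ph_s,j_s)$ is a trajectory on $U$, then $(\hat\ph_s,\hat\jmath_s)$ is a trajectory on $\hat U$.
\end{lemma}

\begin{proof}
We have $\hat\ph^2=\sum_um(u)\ph(u)^2q_u$, so norms are preserved. The log-sum inequality gives
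\[
\hat\ph(z)^2\log\frac{\hat\ph(z)^2}{\hat f(z)^2}\leq\sum_{u\in U}w(u,z)\ph(u)^2\log\frac{\ph(u)^2}{f(u)^2},
\]
and summing over $z\in\hat U$ proves (i).

The difference of two probability distributions on a finite connected set is the divergence of a flow on that set with absolute value at most $1$. Indeed, one may route it along a spanning tree. For each edge $uv$ of $G$, fix such a flow $J_{uv}=-J_{vu}$ on $S_u\cup S_v$ with divergence $q_u-q_v$. Then
\[
\hat\jmath=\sum_{uv\subseteq U}j(u,v)J_{uv}
\]
satisfies (ii). Together with the formula for $\hat\ph^2$, this also gives the assertion about trajectories.

For (iii), we bound the two parts of the cost separately. Let $zz'$ be an edge of $H$. The set $T=T_z\cup T_{z'}$ has diameter at most $R=L(5L+1)$ in $G$. Since $\hat\ph(z)^2$ is the average of $\ph^2$ over $T_z$, both $\hat\ph(z)$ and $\hat\ph(z')$ lie between the minimum and maximum of $\ph$ on $T$. Join two vertices attaining these values by a geodesic $\gamma$. By Cauchy--Schwarz,
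\[
\big(\hat\ph(z)-\hat\ph(z')\big)^2\leq R\sum_{uv\in\gamma}\big(\ph(u)-\ph(v)\big)^2.
\]
A given edge $uv$ lies on $\gamma$ only when $z$ is at bounded distance from $\psi u$, and hence for boundedly many edges $zz'$. Thus $\EE_H(\hat\ph)=O(\EE_G(\ph))$.

Now let $zz'$ be an edge inside $\hat U$, and let $F(zz')$ be the set of edges $uv\subseteq U$ with $z,z'\in S_u\cup S_v$. After enlarging $M$, we have $|F(zz')|\leq M$. If this set is empty then $\hat\jmath(z,z')=0$. Otherwise, choose $uv\in F(zz')$ with $|j(u,v)|$ maximal. Then
\[
|\hat\jmath(z,z')|\leq M|j(u,v)|,\qquad\hat\ph(z)\hat\ph(z')\geq M^{-1}\min(\ph(u),\ph(v))^2.
\]
Applying both parts of Lemma~\ref{lem:psi}, we obtain
\[
\Psi\big(\hat\ph(z)\hat\ph(z'),\hat\jmath(z,z')\big)
\leq M^3\Big(2\Psi\big(\ph(u)\ph(v),j(u,v)\big)+\big(\ph(u)-\ph(v)\big)^2\Big).
\]
Each edge $uv$ belongs to boundedly many of the sets $F(zz')$, so summing over $zz'$ completes the proof.
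\end{proof}

\section{Proof of Theorem~\ref{mainthm}}\label{s:main}

We first prove a continuous-time statement for all bounded networks. Recall that transience of such networks is invariant under quasi-isometry \cite[\S3]{Wo00}.

\begin{theorem}\label{qithm}
Let $\psi$ be a quasi-isometry between the graphs of two bounded networks. There is a constant $C$ such that for all $t\geq1$ and all $x,y$,
\[
C^{-1}\ell_t(x,y)\leq\ell_t'(\psi x,\psi y)\leq C\ell_t(x,y).
\]
If the networks are transient, then also
\[
C^{-1}d(x,y)-C\leq d'(\psi x,\psi y)\leq Cd(x,y)+C.
\]
\end{theorem}

\begin{proof}
Call the graphs $G$ and $H$. By Theorem~\ref{formthm}, we may assume that both have unit conductances. By Lemma~\ref{lem:mass}, and because $d$ does not depend on the masses, we may assume that the masses are those of Lemma~\ref{lem:transfer}. Let $C_0$ be the constant in that lemma. The following two claims give the upper bounds.

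\begin{claim}
For $t\geq1$, we have $\ell'_t(\psi x,\psi y)=O(\ell_t(x,y))$.
\end{claim}

\begin{proof}
Let $U$ contain $x$ and $y$, and let $f,h$ be positive unit vectors on $U$. Take a minimizing trajectory from Lemma~\ref{lem:heat} and transfer it to $\hat U$ by Lemma~\ref{lem:transfer}. Its value, with end vectors $\hat f$ and $\hat h$, is at most $C_0$ times the original value. Applying Lemma~\ref{lem:heat} in $H$, and noting that killing only decreases the semigroup, we get
\[
\ip{\hat f}{P'_t\hat h}\geq\ip f{P_t^Uh}^{C_0}.
\]
Let $f\to e_x$ and $h\to e_y$, and then let $U$ increase to $V(G)$. Since $\hat e_x=\sqrt{q_x}\leq\one_{S_x}$, we obtain
\[
\sum_{z\in S_x}\sum_{z'\in S_y}p_t'(z,z')\geq p_t(x,y)^{C_0}.
\]
Some term is at least $M^{-2}p_t(x,y)^{C_0}$. Lemma~\ref{lem:move} allows us to replace the corresponding pair $(z,z')$ by $(\psi x,\psi y)$.
\end{proof}

\begin{claim}
In the transient case, $\theta'(\psi x,\psi y)=O(\theta(x,y)+1)$.
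\end{claim}

\begin{proof}
We may assume that $\psi x\neq\psi y$. Let $U$ contain $x$ and $y$, and let $(\ph,j)$ be the minimizer in Lemma~\ref{lem:green}. Then $\dv\hat\jmath=q_x-q_y$. Let $J$ be the sum of a flow on $S_x$ with divergence $\one_{\psi x}-q_x$ and a flow on $S_y$ with divergence $q_y-\one_{\psi y}$, each of absolute value at most $1$. Then $\hat\jmath+J$ has divergence $\one_{\psi x}-\one_{\psi y}$.

By the last assertion of Lemma~\ref{lem:green}, $\hat\ph$ is bounded below on $S_x\cup S_y$ by a positive constant. So $J$ is a bounded flow supported on boundedly many edges, on each of which $\hat\ph(z)\hat\ph(z')$ is bounded below. Lemma~\ref{lem:psi}(i) implies $\Psi(a,j_1+j_2)\leq4\Psi(a,j_1)+4\Psi(a,j_2)$. Hence Lemma~\ref{lem:green}, applied in $H$, gives
\[
\theta'_{\hat U}(\psi x,\psi y)\leq\LL_H(\hat\ph,\hat\jmath+J)\leq4C_0\,\theta_U(x,y)+O(1).
\]
As $U$ increases to $V(G)$, the set $\hat U$ increases to $V(H)$, and the claim follows.
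\end{proof}

Since $|\theta-d|\leq\log2$, both upper bounds are proved. For the lower bounds, apply them to a quasi-isometry $\bar\psi\colon V(H)\to V(G)$ for which $\dist(\bar\psi\psi x,x)$ is bounded, and use Lemma~\ref{lem:move}.
\end{proof}

It remains to specialize to groups and pass to discrete time.

\begin{proof}[Proof of Theorem~\ref{mainthm}]
A step distribution $\mu$ defines a bounded network on $\Gamma$, with $m=1$ and $c(u,v)=\mu(u^{-1}v)$ for $u\neq v$. Writing $\pi_\lambda(k)=e^{-\lambda}\lambda^k/k!$, its heat kernel is
\[
p^\mu_t(e,x)=\sum_{k\geq0}\pi_t(k)\mu^{(k)}(x).
\]
The identity map is a quasi-isometry between the networks of $\mu$ and $\nu$, so Theorem~\ref{qithm} applies.

For (ii), let $x\neq y$. Then $e^{-2d_\mu(x,y)}$ is at most the probability that the walk leaves its starting point and later returns, which is a constant smaller than $1$. Thus $d_\mu$ is bounded away from zero on distinct pairs, and so is $d_\nu$. The additive constants in Theorem~\ref{qithm} can therefore be absorbed.

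We turn to (i). Let $0<\lambda\leq n$ and $0\leq k\leq n$, and put $I=k\log(k/\lambda)-k+\lambda$. Stirling's bounds give $e^{-I}/(3\sqrt n)\leq\pi_\lambda(k)\leq e^{-I}$. Also $I\geq(k-\lambda)^2/(2n)$ by Taylor's theorem, and $I\leq(k-\lambda)^2/\lambda$ since $\log r\leq r-1$. Hence
\begin{equation}\label{eq:poisson}
\frac1{3\sqrt n}\,e^{-(k-\lambda)^2/\lambda}\leq\pi_\lambda(k)\leq e^{-(k-\lambda)^2/(2n)}.
\end{equation}
Fix $n\geq1$ and $x\in\supp\nu^{(n)}$, and write $p=p_n^\nu(e,x)$. Below, $C_1,C_2,\dots$ depend only on $\mu$ and $\nu$.

\begin{claim}\label{claim:discrete}
We have $\nu^{(n)}(x)\geq\big(p/(4n)\big)^{C_1}$.
\end{claim}

\begin{proof}
Write $\nu=\alpha\delta_e+(1-\alpha)\nu_0$ with $\alpha=\nu(e)\in(0,1)$, and put $\lambda=(1-\alpha)n$. Then $p=\sum_k\pi_\lambda(k)\nu_0^{(k)}(x)$. By the Chernoff bound, the terms with $k>n$ contribute at most $e^{-\alpha^2n/2}$. If $p\leq2e^{-\alpha^2n/2}$, the claim holds because $\nu^{(n)}(x)$ is at least the $n$th power of the smallest atom of $\nu$.

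Otherwise, some $k\leq n$ satisfies $\pi_\lambda(k)\nu_0^{(k)}(x)\geq p/(4n)$. By \eqref{eq:poisson}, $e^{-(k-\lambda)^2/(2n)}\geq p/(4n)$. Since $n-k-\alpha n=\lambda-k$, a second use of \eqref{eq:poisson} gives
\[
\pi_{\alpha n}(n-k)\geq\frac1{3\sqrt n}\Big(\frac p{4n}\Big)^{2/\alpha}.
\]
The claim now follows from
\[
\nu^{(n)}(x)\geq\binom nk(1-\alpha)^k\alpha^{n-k}\nu_0^{(k)}(x)
=\frac{\pi_{\alpha n}(n-k)}{\pi_n(n)}\,\pi_\lambda(k)\nu_0^{(k)}(x)
\geq\frac1{3\sqrt n}\Big(\frac p{4n}\Big)^{1+2/\alpha}.\qedhere
\]
\end{proof}

Put $\epsilon=\mu^{(n)}(x)$. By \eqref{eq:poisson}, $p_n^\mu(e,x)\geq\pi_n(n)\epsilon\geq\epsilon/(3\sqrt n)$. Combining this with Theorem~\ref{qithm} and Claim~\ref{claim:discrete} yields
\[
\nu^{(n)}(x)\geq\big(\epsilon/(4n)\big)^{C_2}.
\]
Finally, $\epsilon\leq\max\mu<1$, and on an infinite group $\sup_x\mu^{(n)}(x)=O(n^{-1/2})$ \cite[\S14]{Wo00}. These two bounds imply $\epsilon^{C_3}\leq1/(4n)$, which proves (i).
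\end{proof}

Theorem~\ref{qithm} allows an estimate for one convenient walk to be used for all others. Here is an example, which includes many amenable groups.

\begin{corollary}\label{cor:lamp}
Let $A$ be a nontrivial finite group and $B$ an infinite finitely generated group. On any finitely generated group quasi-isometric to $A\wr B$, the Green metric of every step distribution is bi-Lipschitz equivalent to the word metric.
\end{corollary}

\begin{proof}
A Green metric is always bounded away from zero on distinct pairs, and is at most a constant times the word metric. By Theorem~\ref{qithm}, it is enough to find one step distribution on $A\wr B$ whose Green function decays exponentially. We use the standard switch--walk--switch measure $\mu$. In each step, the current lamp is randomized, the lamplighter makes a lazy simple random walk step in $B$, and the new lamp is randomized.

Let $W_n$ be the set of sites visited by time $n\geq1$. Given the path in $B$, the lamps on $W_n$ are independent and uniform. An element $x$ can be reached only if $W_n$ contains its lit lamps and its lamplighter position. In that case, traversing a spanning tree of $W_n$ shows that $x$ has word length $|x|\leq3|W_n|$ with respect to $\supp\mu$. Hence
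\[
\sum_{n\geq1}\mu^{(n)}(x)\leq2^{-|x|/6}\sum_{n\geq1}\E\,2^{-|W_n|/2}.
\]
If $U\subseteq B$ has $k$ vertices, each of them is joined to the complement by a path of length at most $k$. So $g_U=O(k)$, and the expected time to leave $U$ is $O(k^2)$. The last sum is therefore $O(\sum_kk^22^{-k/2})$, which is finite.
\end{proof}

\section{Concluding Remarks}\label{s:conclusion}

The exponent $K$ in Theorem~\ref{sharpthm} is optimal, as one sees by taking $c'=Kc$ and $x=y$ and letting $t\to0$. A power is also necessary in Theorem~\ref{mainthm}. On the free group generated by $a$ and $b$, the lazy simple random walk $\nu$ visits $a^k$ with probability $3^{-k}$. A step distribution with $\mu(a)=2/5$ visits $a^k$ with probability at least $(2/5)^k$. Summing over $n$ rules out any bound of the form $\mu^{(n)}(x)\leq C\nu^{(Cn)}(x)$.

Pittet and Saloff-Coste \cite{PS00} also treat symmetric measures with finite second moment. Our theorem cannot extend that far. On $\Z$, a measure with polynomial tails reaches $n$ in $n$ steps with polynomially small probability, whereas for the lazy simple random walk this probability is exponentially small.

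\begin{question}
For which symmetric measures $\mu$ of infinite support does Theorem~\ref{mainthm} hold? Is a finite exponential moment sufficient?
\end{question}

By Theorem~\ref{qithm}, every transient group carries a Green metric that is determined, up to constants, by its word metric. Lemma~\ref{lem:green} describes it analytically, but a more geometric description would be useful. Non-amenable groups and the groups in Corollary~\ref{cor:lamp} are examples of the simplest possible behavior.

\begin{question}
For which amenable groups is the Green metric bi-Lipschitz equivalent to the word metric?
\end{question}

\end{document}
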